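\documentclass[12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PL}{\mathcal{PL}}
\newcommand{\tri}{\mathcal{T}}
\newcommand{\del}{\partial}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Lamination spaces via spun-normal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The essential surfaces in a closed hyperbolic 3--manifold span a space of projective measured laminations. It is shown in this paper that every finite simplicial complex occurs as this space. The proof rests on an estimate for the boundary curves of spun-normal surfaces in octahedral link complements, which makes it possible to list all essential surfaces in certain explicit Dehn fillings. As an application, we construct Haken manifolds whose only connected essential surface has genus superpolynomial in the number of tetrahedra.
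\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, orientable, hyperbolic 3--manifold. An \define{essential surface} in $M$ is a non-empty, closed, embedded, 2--sided surface $F$ whose components are $\pi_1$--injective and are not spheres. For $g\in\pi_1M$, let $\ell_F(g)$ be the least number of points in which a loop freely homotopic to $g$ meets $F$. This is the translation length of $g$ on the tree dual to $F$. The \define{projective lamination space} $\PL(M)$ is the closure of the set of projective classes of the functions $\ell_F$ in the projectivisation of $\RR_{\ge0}^{\pi_1M}$. The purpose of this paper is to determine which polyhedra arise as $\PL(M)$.

One dimension lower, the same definition gives Thurston's sphere of measured laminations. The theory for 3--manifolds was developed by Oertel~\cite{Oer88}, Morgan and Shalen~\cite{MS88} and Hatcher~\cite{Hat99}, using the branched surfaces of Floyd and Oertel~\cite{FO84}. It describes the space by finitely many cells, but leaves open what the union of these cells can look like. Floyd and Hatcher~\cite{FH88} worked out the analogous space for 2--bridge link complements. More recently, Dunfield, Garoufalidis and Rubinstein~\cite{DGR22} computed a closely related complex of normal surfaces for almost 60,000 manifolds and used it to count essential surfaces; see also \cite{Ell26,LT26}. We are not aware of an earlier realisation theorem for these spaces.

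It is easy to build a manifold that contains prescribed surfaces. The difficulty is to exclude all others, of every genus. For this we use standard spun-normal surface theory, as Cooper, Tillmann and Worden~\cite{CTW} do in computing the Thurston norm: a spun-normal surface is recorded by its quadrilaterals alone, its boundary curves are read off by linear functionals, and fibres are treated separately. Our first step (Section~\ref{sec:spun}) is to localise these functionals in an octahedral link complement. This shows that no essential surface crosses the cores of a Dehn filling whose slopes are long and all of the same sign.

The surfaces that remain are encoded by graphs in a 2--complex (Section~\ref{sec:tracks}). In Section~\ref{sec:hub} we construct a handlebody that can be attached in an arbitrary pattern and that no essential surface needs to enter. With it, the essential surfaces become the solutions of a prescribed system of tropical equations (Section~\ref{sec:systems}). Their intersection numbers are analysed in Section~\ref{sec:lengths}, and this gives the main theorem:

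\begin{theorem}\label{thm:main}
For every non-empty finite simplicial complex $K$ there is a closed, orientable, hyperbolic 3--manifold $M$ such that $\PL(M)$ is homeomorphic to $K$. A triangulation of $M$ can be computed in time polynomial in the number of simplices of $K$.
\end{theorem}

Thus hyperbolicity places no restriction on the polyhedra that occur, either locally or globally. We do not address whether $\PL(M)$ is always a polyhedron. Triviality of finitely presented groups is undecidable~\cite{Rab58}, so the theorem has the following consequence.

\begin{corollary}
There is no algorithm that decides, given a triangulation of a closed hyperbolic 3--manifold $M$, whether $\PL(M)$ is simply connected.
\end{corollary}

In Section~\ref{sec:application} we apply the construction to the least genus of an essential surface. If a Haken manifold is triangulated with $t$ tetrahedra, then it contains an essential surface of genus at most $2^{O(t)}$, by Jaco and Oertel~\cite{JO84} and Hass, Lagarias and Pippenger~\cite{HLP99}. Exponential lower bounds are known for spanning discs~\cite{HST03} and for the Thurston norm~\cite{BD17}. These concern surfaces with a given boundary or in a given homology class, and do not rule out other essential surfaces of small genus. We show that there is no polynomial bound:

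\begin{theorem}\label{thm:genus}
For each $n\ge1$ there is a closed, orientable, hyperbolic 3--manifold that has a triangulation with $O(n^2)$ tetrahedra and contains exactly one connected essential surface up to isotopy. The genus of this surface is greater than $2^{n-1}$.
\end{theorem}

Several ingredients come from earlier work. The octahedral manifolds are those of Agol~\cite{Ago03} and of Costantino and D.~Thurston~\cite{CT08}. The description of their closed surfaces as tubed pants is due to Agol, and the helical braid in Section~\ref{sec:hub} is modelled on the small links of Agol and Worden~\cite{Wor19}. They choose their fillings by the finiteness theorem of Hatcher~\cite{Hat82}, for which Proposition~\ref{prop:slopes} is an effective substitute. The use of long tubes to obtain incompressibility goes back to \cite{FF98}, and our equations are the four-point condition for tree metrics~\cite{Bun74}.

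\section{Spun-normal surfaces in octahedral manifolds}\label{sec:spun}

This section associates a closed hyperbolic manifold $M_X$ to a special polyhedron $X$, and shows that its essential surfaces avoid the cores of the filling.

\subsection{Special polyhedra}

Take a finite connected 4--valent graph, possibly with loops and multiple edges. A \define{corner} is an unordered pair of half-edges at a vertex. Two corners at a vertex are \define{adjacent} if they share a half-edge, and \define{opposite} otherwise. For each edge, choose a bijection between the three corners containing one of its half-edges and the three containing the other. These bijections arrange the corners into cycles. Attaching a disc along each cycle gives a \define{special polyhedron} $X$, and the discs are its \define{regions}. A region $R$ is a polygon with $k_R$ corners and $k_R$ sides.

The \define{block} $Q$ is the exterior in $S^3$ of the 1--skeleton of a tetrahedron. Its boundary consists of four pairs of pants and six annuli. We use two elementary descriptions.
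\begin{enumerate}
\item[(Q1)] $Q$ is the product of a four-holed sphere with an interval. The top consists of any given annulus and its two neighbouring pants, the bottom consists of the opposite annulus and the other two pants, and the remaining four annuli are vertical.
\item[(Q2)] If $P$ is one of the pants, then $Q$ is a collar of $P$ with a 1--handle attached.
\end{enumerate}
Take an oriented block for each vertex of $X$, with pants indexed by half-edges and annuli by corners. For each edge $e$, glue the two corresponding pants by an orientation reversing map realising the bijection, and call the resulting pants $P_e$. This gives an oriented manifold $N=N_X$ with one boundary torus $T_R$ for each region. The torus $T_R$ is a cyclic union of $k_R$ annuli. Curves parallel to their cores are \define{horizontal}, and their class is denoted $\mu_R$.

A block with its annuli removed is the union of two regular ideal octahedra, glued along four pairwise non-adjacent faces. Each pair of pants consists of two ideal triangles meeting along three \define{seams}. Gluing by isometries makes the interior of $N$ a complete hyperbolic manifold \cite{Ago03,CT08}. It has disjoint cusp neighbourhoods in which every vertex of an octahedron contributes a unit square. Each annulus therefore has width $1$ and circumference $2$.

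Divide each octahedron into four tetrahedra around an \define{axis}. This gives a geometric ideal triangulation $\tri$ of $N$, whose edges are the seams and the axes. On $T_R$ choose a simple normal curve $\lambda_R$ that crosses each annulus once and meets each of its triangles at most once. Orient it so that $\iota(\mu_R,\lambda_R)=1$ for the boundary orientation of $\del N$.

\subsection{Quadrilateral coordinates}

We recall what is needed from \cite{Til08} and \cite[\S2]{CTW}. Let $x$ assign a real number to each quadrilateral type in $\tri$. An edge $e$ of a tetrahedron $\sigma$ meets one type $q'$ of positive slope and one type $q''$ of negative slope. Put $s_{\sigma,e}(x)=x(q')-x(q'')$. The three such numbers at an ideal vertex of $\sigma$ sum to zero. We call $x$ a \define{solution} if their sum around each edge of $\tri$ is zero. For an oriented normal curve $\gamma$ on $\del N$, the \define{boundary functional} is
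\[
\nu_\gamma(x)=\sum\pm s_{\sigma,e}(x).
\]
There is one term for each arc of $\gamma$, the edge $e$ is the one that the arc cuts off, and the sign records whether it lies to the left or to the right. We use three known facts.
\begin{enumerate}
\item[(F1)] If $x$ is a solution, then $\gamma\mapsto\nu_\gamma(x)$ is a linear function on $H_1(\del N)$. The coordinate $x$ of an embedded spun-normal surface is a non-negative solution that is non-zero on at most one type in each tetrahedron. If the surface has $c\ge0$ boundary curves of slope $\alpha$ on $T_R$, then $\nu_\gamma(x)=\pm c\,\iota(\alpha,\gamma)$ on $T_R$ \cite[\S3]{Til08}.
\item[(F2)] If two solutions $x$ and $u$ are supported on the same choice of one quadrilateral type in each tetrahedron, then
\[
\sum_R\bigl(\nu_{\mu_R}(x)\,\nu_{\lambda_R}(u)-\nu_{\lambda_R}(x)\,\nu_{\mu_R}(u)\bigr)=0.
\]
Indeed, by \cite{NZ85,Neu92} the left side is a constant multiple of the Neumann--Zagier form of $x$ and $u$, and this form only pairs distinct types in a common tetrahedron; see also \cite{GHHR16}.
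\item[(F3)] A connected, 2--sided, incompressible and $\del$--incompressible surface in $N$ that is not a virtual fibre is isotopic to a spun-normal surface. This is Walsh's theorem \cite[Theorem 1.6]{Wal11}, which applies since the edges of $\tri$ are geodesics.
\end{enumerate}

\subsection{Boundary slopes}

\begin{proposition}\label{prop:slopes}
There is an integer $C>0$, independent of $X$, with the following properties. The slopes $\alpha_R=\lambda_R+Ck_R\,\mu_R$ have length greater than $2\pi$. Moreover, $N_X$ contains no connected, 2--sided, incompressible and $\del$--incompressible surface whose boundary is non-empty and consists of curves of these slopes.
\end{proposition}

\begin{proof}
The first statement holds for large $C$, since the length of $\lambda_R$ is bounded by a fixed multiple of $k_R$. Suppose that $S$ is a surface as in the second statement. We will find real numbers $a_R$, not all zero, and $b_R$ such that
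\begin{equation}\label{eq:estimate}
C\sum_R k_Ra_R^2=\sum_R a_Rb_R
\qquad\text{and}\qquad
|b_R|\le C_1\sum_{v}c_v .
\end{equation}
Here $C_1$ is a universal constant, the last sum has a term for the vertex $v$ of each corner of $R$, and $c_v$ is the maximum of $|a_{R'}|$ over the regions $R'$ at $v$. It follows that
\[
C\sum_Rk_Ra_R^2\;\le\;6C_1\sum_vc_v^2\;\le\;6C_1\sum_Rk_Ra_R^2,
\]
which is a contradiction if $C>6C_1$.

First suppose that $S$ is not a virtual fibre. Make it spun-normal, with coordinate $x$, and put $a_R=\nu_{\mu_R}(x)$. By (F1), the $a_R$ are not all zero and $\nu_{\lambda_R}(x)=-Ck_Ra_R$. Let $x_v\in\RR^{24}$ be the part of $x$ in the block at $v$. Define $\Lambda\colon\RR^{24}\to\RR^{14}$ by summing the $s_{\sigma,e}$, over the tetrahedra of the block, at each of its two axes and twelve seams. Then $\Lambda x_v$ vanishes at the axes. Let $s_1,s_2,s_3$ be its values at the seams of one pair of pants. Evaluating $\nu$ on a horizontal curve just inside the block shows that the three sums $s_i+s_j$ are, up to sign, the numbers $a_R$ at the three boundary curves. Hence $\|\Lambda x_v\|_\infty\le\frac32c_v$.

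The polyhedron $\{y\ge0:\Lambda y=\Lambda x_v\}$ is the sum of its recession cone and the convex hull of its vertices. By Cramer's rule, the vertices are bounded by a fixed multiple of $\|\Lambda x_v\|_\infty$. So $x_v=y_v+u_v$, where $y_v,u_v\ge0$, $\Lambda u_v=0$ and $\|y_v\|_\infty\le C_0c_v$ for a universal $C_0$. Since $\Lambda u_v=0$ in every block, $u=(u_v)$ is a solution and $\nu_{\mu_R}(u)=0$ for all $R$. Its support is contained in that of $x$. Thus (F2) gives $\sum a_R\,\nu_{\lambda_R}(u)=0$. This is \eqref{eq:estimate} with $b_R=-\nu_{\lambda_R}(x-u)$.

Next suppose that $S$ is a fibre. Let $\phi\in H^1(N;\RR)$ be its dual class, and put $a_R=\phi(\mu_R)$. Again these are not all zero, and $\phi(\lambda_R)=-Ck_Ra_R$. Fix a triangulation of $Q$ that is compatible with all gluings. The first homology of a pair of pants, and of a block, is generated by horizontal curves. We can therefore choose cocycles representing $\phi$ on each $P_e$, and then extend them to cocycles representing $\phi$ on each block, with values at most $C_0c_v$ on the block at $v$. They combine to a cocycle $y$ on $N$, and $u=\phi-[y]$ vanishes on every $\mu_R$. The cup product of two classes from $N$ evaluates to zero on $\del N$, so $\sum a_R\,u(\lambda_R)=0$. This is \eqref{eq:estimate} with $b_R=-y(\lambda_R)$.

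An embedded virtual fibre that is not a fibre divides $N$ into two twisted $I$--bundles. In this case $\pi_1N$ acts on a line as the infinite dihedral group. Each peripheral subgroup is abelian and contains a non-trivial translation, so it acts by translations. Hence the double cover in which $S$ becomes a fibre is trivial over each boundary torus and each block. It is therefore $N_{X'}$ for a double cover $X'$ of $X$, and the previous case applies to it.
\end{proof}

Fix such a $C$, and let $M_X$ be the filling of $N_X$ along the slopes $\alpha_R$. It is hyperbolic by the $2\pi$--theorem~\cite{BH96} and geometrisation. Since $\alpha_R$ meets $\mu_R$ once, we can write the filling solid torus as $V_R=R\times S^1$, with horizontal circles on its boundary.

If $X$ has $n$ vertices, then a triangulation of $M_X$ with $O(n)$ tetrahedra can be computed in polynomial time. To do so, truncate and subdivide $\tri$, subdivide each $T_R$ along a curve of slope $\alpha_R$, attach a disc along this curve and cone off the remaining ball. This takes $O(k_R)$ tetrahedra for each $R$, and $\sum k_R=6n$.

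\section{Tracks}\label{sec:tracks}

We now describe the essential surfaces in $M_X$ by graphs in $X$, and give the moves that relate these graphs.

\subsection{Tubed surfaces}

Thicken each $P_e$ to a \define{collar} $P_e\times e$. A \define{track} $\tau$ consists of finitely many points in the interiors of the edges of $X$ and, in each region, disjoint arcs joining in pairs all the points on its sides. The \define{weight} of an edge is the number of its points. The track determines a closed surface $F_\tau\subset M_X$, with a pair of pants over each point and an annulus over each arc. We say that $\tau$ \define{represents} any surface isotopic to $F_\tau$.

The next proof follows Agol~\cite{Ago03}; compare \cite[\S3]{Wor19}.

\begin{proposition}\label{prop:tubed}
Every essential surface $F$ in $M_X$ is represented by a track.
\end{proposition}

\begin{proof}
Isotope $F$ to meet the solid tori $V_R$ in the least number of meridian discs. Then $F\cap N$ is incompressible. A component with boundary is not a disc or a boundary parallel annulus, so it is $\del$--incompressible. By Proposition~\ref{prop:slopes} there is no such component, and $F\subset N$.

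Consider the positions of $F$ in which it meets the solid tori in annuli with horizontal boundary, and every component of $F'=F\cap N$ has negative Euler characteristic. The number of annuli is bounded in terms of $\chi(F)$, and we choose a position with the most. The surface $F'$ is incompressible and $\del$--incompressible in $N$. It also has the following property.
\begin{enumerate}
\item[($*$)] If an embedded annulus joins a curve $\beta\subset F'$ to a horizontal curve on $\del N$, and is otherwise disjoint from $F'$, then $\beta$ is peripheral in $F'$.
\end{enumerate}
Otherwise, an isotopy along the annulus would increase the number of annuli.

Make $\del F'$ disjoint from the pants $P_e$, and minimise the number of curves in which $F'$ meets them. These curves are peripheral in the pants. An outermost one cuts off an annulus of $P_e$, and by $(*)$ it also cuts off an annulus of $F'$. The union of the two annuli is boundary parallel, since $N$ is hyperbolic. The region of parallelism contains no other part of $F'$, since $F'$ has no annulus components. An isotopy across it removes the curve. Hence each component of $F'$ lies in a block.

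A block is the double, along four hexagons, of a tetrahedron with a neighbourhood of its 1--skeleton removed. Minimise the intersection of $F'$ with the hexagons, keeping $\del F'$ horizontal. Then each component is the double of a disc whose boundary is a normal curve on the tetrahedron. Such a curve either links a vertex or has length divisible by four. Suppose the second kind occurs, separating the vertices $a,b$ from the other two. Let $\Delta$ be the disc containing $a,b$ that is bounded by the outermost such curve. An arc of the 1--skeleton in $\Delta$ with both ends on $\del\Delta$ would give a $\del$--compression of $F'$. So $\del\Delta$ has length at most six, and hence bounds a quadrilateral. The double of a rectangle between this quadrilateral and the edge $ab$ then violates $(*)$.

Thus $F'$ consists of parallel copies of the $P_e$. The annuli in each $V_R$ are incompressible, and so can be isotoped to lie over arcs in $R$.
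\end{proof}

\subsection{Folds and pushes}

A \define{fold} is an arc of a track with both ends on the same side of its region. If there is a fold, then $F_\tau$ is compressible. Indeed, an innermost fold gives two parallel pants joined by an annulus. An essential arc in the pants, with both ends at this annulus, sweeps out a compressing disc. So tracks representing essential surfaces have no folds.

A corner is \define{occupied} if some arc joins its two sides and cuts it off. If there are no folds, then the outermost such arc ends at the points nearest to the corner. Suppose that the half-edges at $v$ lie on edges $e_1,\ldots,e_4$, that $e_1\neq e_2$, and that the corner $e_1e_2$ is occupied. By (Q1), we can isotope the corresponding four-holed sphere across the block. We call this a \define{push}. It moves one point from each of $e_1,e_2$ to each of $e_3,e_4$, and replaces the arc at the corner $e_1e_2$ by one at the corner $e_3e_4$. The other arcs ending at the two points slide past $v$.

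\begin{lemma}\label{lem:moves}
Let $\tau$ represent an essential surface.
\begin{enumerate}
\item At a vertex with four distinct edges, no two adjacent corners are occupied.
\item Suppose that a region has a corner at $v$ between distinct edges $e,e'$, and that all its other sides have weight zero. Then pushes across $v$ make the weights of $e$ and $e'$ zero.
\end{enumerate}
\end{lemma}

\begin{proof}
If $e_1e_2$ and $e_1e_3$ are both occupied, then pushing the first turns the outermost arc at the second into a fold on $e_3$. In (2), every arc in the region joins $e$ to $e'$, so we can push until none is left.
\end{proof}

\section{The hub}\label{sec:hub}

A \define{partial polyhedron} $Y$ is defined like a special polyhedron, except that some half-edges, called \define{legs}, are left unpaired. The corners now form cycles, along which regions are attached, and paths from leg to leg. The legs and paths are the vertices and edges of a trivalent graph, the \define{link} of $Y$. The \define{length} of an edge of the link is its number of corners. Legs are not counted among the edges of $Y$.

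When $Y$ is part of a special polyhedron $X$, let $Z\subset M_X$ be the union of the blocks, collars and solid tori of $Y$. Then $\del Z$ has a pair of pants for each leg and an annulus for each edge of the link. The aim of this section is to prove the following.

\begin{proposition}\label{prop:hub}
Let $\Gamma$ be a connected trivalent graph with $m\ge4$ vertices, and let $\epsilon$ be an edge that is not a loop. One can construct in polynomial time a partial polyhedron $Y$, with link $\Gamma$ and $O(m^2)$ vertices, such that the following hold for every $X$ containing $Y$. Write $A\subset\del Z$ for the annulus of $\epsilon$, and $B$ for the closure of $\del Z\setminus A$.
\begin{enumerate}
\item $Z$ is a handlebody.
\item Every essential surface in $M_X$ is represented by a track in which all edges of $Y$ have weight zero.
\item $A$ and $B$ are $\pi_1$--injective in $Z$. The graph whose vertices are the components of the preimage of $B$ in the universal cover $\wt Z$, and whose edges are the lifts of $A$, has no loops or multiple edges. Some element $a\in\pi_1Z$ preserves no vertex and no edge of this graph.
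\end{enumerate}
\end{proposition}

We call $Y$ a \define{hub}.

\subsection{Construction}

Let $\delta$ be an edge of the link of a partial polyhedron, joining distinct legs. Attach a new vertex to these two legs, which become its \define{inputs}. Close $\delta$ to a region through the corner between the inputs. Continue the other two paths at each input to the two new legs, one to each. This changes the link by a \define{Whitehead move} on $\delta$. Either of the two Whitehead moves can be realised, and the inverse of a move is again a move. The edge replacing $\delta$ has length one, and each edge adjacent to $\delta$ gets longer.

Any two connected trivalent graphs with $m$ vertices are related by $O(m^2)$ Whitehead moves. To see this, cut each graph open to a tree and label the leaves so that the pairings agree. Then turn both trees into caterpillars, and sort the leaves by adjacent transpositions.

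The hub is built in three stages. For the first, draw the braid $(\sigma_1\sigma_2\cdots\sigma_{m-1})^m$ downwards in the plane, and join the top endpoints $2k-1$ and $2k$ by a \define{cap} for each $k$. Regard the crossings as vertices and the bottom endpoints as legs. At each vertex, four corners belong to faces of the diagram and two belong to the strands passing through. Following faces and strands defines a partial polyhedron, the \define{core}. Its regions are the faces that are enclosed by the diagram. Its link is a cycle of length $m$ with $m/2$ chords.

In the second stage, apply $O(m^2)$ Whitehead moves to change the link to $\Gamma$.

In the third stage, take a spanning tree of $\Gamma$ containing $\epsilon$. Order its edges so that $\epsilon$ is last and every other edge is adjacent to a later one. On each edge in turn, perform a move followed by its inverse, twice. The link is still $\Gamma$, and now every edge other than $\epsilon$ has length at least four.

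We need some notation for the core. Let $v_{ij}$ be the crossing $\sigma_j$ in the $i$th row, where $1\le i\le m$ and $1\le j\le m-1$. It has two upper and two lower half-edges. For $j\le m-2$, the \define{rung} $h_{ij}$ joins the lower right of $v_{ij}$ to the upper left of $v_{i,j+1}$. For $i<m$, let $\Delta_{ij}$ be the face directly below $v_{ij}$. Its vertices are those of $v_{ij}$, $v_{i,j+1}$, $v_{i+1,j}$ and $v_{i+1,j-1}$ that exist. The first cap bounds a monogon at $v_{11}$, and for $k\ge2$ the $k$th cap bounds a bigon with $h_{1,2k-2}$.

\begin{proof}[Proof of Proposition~\ref{prop:hub}(1)]
The solid torus added in a Whitehead move is a product between the annulus of $\delta$ and an annulus of the new block. By (Q1), the move therefore only adds a product neighbourhood to part of the boundary. Now build the core one vertex at a time, row by row. The vertex $v_{11}$ is added by a Whitehead move to the collar of the first cap, which is a handlebody. Each $v_{1j}$ with $j$ even is attached along a single leg, and adds a 1--handle by (Q2). Every other vertex of $Y$ is added by a Whitehead move.
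\end{proof}

\subsection{Clearing the hub}

\begin{proof}[Proof of Proposition~\ref{prop:hub}(2)]
Write $w$ for weights. Give the upper right edge of $v_{ij}$ the cost $3^{m-i}$ for $i\ge2$, and give all other edges of $X$ the cost zero. Among the tracks representing the surface, choose one whose points have least total cost. For $i\ge2$, the upper right edge of $v_{ij}$ costs more than the other three edges at $v_{ij}$ together. So no corner containing it at $v_{ij}$ is occupied, since a push would lower the cost.

For $i<m$ and $j\ge2$, the rung $h_{i+1,j-1}$ is a side of $\Delta_{ij}$, and the two neighbouring sides are the upper right edges of its endpoints. No arc joins the rung to either of them. If $j=m-1$, then $\Delta_{ij}$ is a triangle, so $w(h_{i+1,m-2})=0$. Otherwise it is a square with fourth side $h_{ij}$, so $w(h_{i+1,j-1})\le w(h_{ij})$. Hence for each $j\le m-2$,
\[
w(h_{mj})\le w(h_{m-1,j+1})\le\dots\le w(h_{j+2,m-2})=0.
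\]

We now disregard the cost, and treat the vertices $v_{ij}$ with $i<m$ in reverse order, beginning with $v_{m-1,m-1}$. Two sides of $\Delta_{ij}$ are the lower edges of $v_{ij}$. Each of the others is a rung of the last row, or a lower edge of a vertex already treated, and has weight zero. By Lemma~\ref{lem:moves}(2), we can push upwards across $v_{ij}$ until its lower edges have weight zero. This changes only its upper edges. At the end, the caps have weight zero as well, since otherwise their faces would contain folds. So all edges of the core have weight zero.

Finally, treat the remaining vertices of $Y$ in the order in which they were added. The region closed up at such a vertex has the two inputs as sides. Its other sides are edges of the core or inputs of earlier vertices. Lemma~\ref{lem:moves}(2) clears the two inputs without affecting the edges cleared before.
\end{proof}

\subsection{Geometry of the hub}

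\begin{proof}[Proof of Proposition~\ref{prop:hub}(3)]
Double the union of the blocks of $Y$ along the pants of the legs. This gives an octahedral hyperbolic manifold with a reflection $\rho$. It has two cusps for each region of $Y$, and one for each edge of $\Gamma$. The double $DZ$ of $Z$ along $B$ is a Dehn filling of all cusps except that of $\epsilon$. The slope at a region is $\alpha_R$ or its mirror image. The slope at an edge of $\Gamma$ is the double of an arc crossing its annulus, and has length at least $8$.

All these lengths exceed $2\pi$. The $2\pi$--theorem~\cite{BH96} gives the interior of $DZ$ a complete metric of pinched negative curvature, which is hyperbolic on the remaining cusp. In each filling solid torus this metric is a warped product about a geodesic core, so it can be chosen invariant under $\rho$. The fixed set $B$ is then totally geodesic.

Thus $\wt Z$, with the lifts of $A$ removed, is a convex set bounded by disjoint totally geodesic planes. Each lift of $A$ corresponds to a parabolic point at which two distinct planes are asymptotic, and different lifts correspond to different points. Two disjoint planes share at most one point at infinity. This proves the first two statements. For $a$ we take the core of a solid torus of $Y$, which is a closed geodesic in the interior of $Z$.
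\end{proof}

\section{The manifold of a system}\label{sec:systems}

In this section we build a manifold from a system of tropical equations, and list its essential surfaces.

\subsection{Systems}

A \define{constraint} is a triple $[t_1,t_2,t_3]$, where each $t_i$ is a sum of two variables, not necessarily distinct. It is satisfied if the largest of the three values occurs at least twice. In particular, $[t,t,t']$ expresses the inequality $t\ge t'$, and two such constraints express the equation $t=t'$. A \define{system} $\Sigma$ is a finite list of constraints, with three distinguished variables $p,s,r$, such that:
\begin{enumerate}
\item[(S1)] every variable occurs in a constraint, and every constraint involves $p$;
\item[(S2)] the list includes the equation $r+p=s+s$, and $r$ occurs nowhere else;
\item[(S3)] every real solution satisfies $p\le z\le s$ for all variables $z\ne r$.
\end{enumerate}
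A solution is \define{normalised} if $r=2p>0$. Let $\PP(\Sigma)$ be the space of normalised solutions modulo scaling. It is compact by (S3). Theorems~\ref{thm:main} and~\ref{thm:genus} are special cases of the following construction.

\begin{theorem}\label{thm:system}
For each system $\Sigma$ with $n$ constraints, one can construct in polynomial time a closed, orientable, hyperbolic 3--manifold $M_\Sigma$, triangulated with $O(n^2)$ tetrahedra, such that $\PL(M_\Sigma)$ is homeomorphic to $\PP(\Sigma)$.
\end{theorem}

\subsection{Construction}

We first build a 2--complex, starting with a base vertex.

For each constraint, add a vertex, four edges $e_1,\ldots,e_4$ from it to the base vertex, six loops $f_{ij}$ at the base vertex, and six triangles with sides $e_i,f_{ij},e_j$. Label the loops by variables so that the constraint is
\[
[\,f_{12}+f_{34},\;f_{13}+f_{24},\;f_{14}+f_{23}\,].
\]
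Add one more triangle, the \define{special triangle}, whose sides are three new loops labelled $p$, $p$ and $r$. Finally, for each variable $z$, orient the loops $z_1,\ldots,z_k$ labelled by it. Attach bigons along $z_jz_{j+1}^{-1}$ for $j<k$, and along $z_kz_1$.

Every edge now occurs three times as a side, and the link of each constraint vertex is the 1--skeleton of a tetrahedron. The link $\Gamma$ of the base vertex is trivalent. The bigons connect all ends of loops with a given label, and the triangles connect the labels in a given constraint. So $\Gamma$ is connected by (S1). Let $\epsilon$ be the corner of the special triangle between the two sides labelled $p$.

Replace a neighbourhood of the base vertex by the hub of $(\Gamma,\epsilon)$. The result is a special polyhedron $X$ with $O(n^2)$ vertices, and we put $M=M_\Sigma=M_X$. We keep the names triangle and bigon for the regions outside the hub, and also say that an edge of $\Gamma$ is occupied if an arc cuts off its path.

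\subsection{Standard tracks}

A track that has no folds and misses the edges of the hub is determined by its weights, since the regions it meets are in effect triangles and bigons. The bigons force all loops with the same label to have the same weight, which we regard as the value of that variable. At a constraint vertex, let $w_i$ be the weight of $e_i$ and let $c_{ij}$ be the number of arcs at the corner $e_ie_j$. Then
\begin{equation}\label{eq:corners}
f_{ij}=w_i+w_j-2c_{ij},
\end{equation}
and there are $w_i-c_{ij}$ arcs between $e_i$ and $f_{ij}$.

\begin{lemma}\label{lem:positive}
Take a solution of $\Sigma$ with $0<r\le2p$. Suppose that real numbers $w_i$ and $c_{ij}\ge0$ satisfy \eqref{eq:corners}, and that no two adjacent $c_{ij}$ are positive. Then $w_i-c_{ij}>0$ for all $i\neq j$.
\end{lemma}

\begin{proof}
We first note that $f_{ij},f_{ik},f_{jk}$ satisfy strict triangle inequalities. All variables other than $r$ lie in $[p,\frac32p]$, so this is clear if $r$ does not occur. If it does, then by (S2) one of the three is $s$, and it suffices to observe that $s+p>r$. Now
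\[
0<f_{ij}+f_{ik}-f_{jk}=2(w_i-c_{ij}-c_{ik}+c_{jk}).
\]
If $c_{ij}>0$, then $c_{ik}=c_{jk}=0$ and the claim follows. Otherwise we need $w_i>0$. This follows from the same inequality, applied to a pair $j,k$ with $c_{jk}=0$.
\end{proof}

Let $w$ be a normalised solution. At each constraint vertex, define $w_2,w_3,w_4$ by $w_i+w_j=f_{ij}$ for $2\le i<j\le4$. Put $w_1=\max_j(f_{1j}-w_j)$, and define the $c_{ij}$ by \eqref{eq:corners}. The three numbers $f_{1j}-w_j$ differ from the three sums in the constraint by a common constant. So at most one $c_{ij}$ is non-zero, and it is a positive $c_{1j}$. By Lemma~\ref{lem:positive}, all numbers of arcs are non-negative.

If they are integers, we obtain a track. If moreover its surface is 2--sided, we call the surface \define{standard} and denote it by $F_w$. Every rational normalised solution has a multiple of this kind, since a track with even numbers of arcs gives a 2--sided surface. In a standard track, every edge of $\Gamma$ is occupied except $\epsilon$, which carries $p-r/2=0$ arcs.

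\begin{proposition}\label{prop:standard}
Every essential surface $F$ in $M$ is isotopic to a standard surface.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:hub}(2), $F$ is represented by a track that misses the edges of the hub. By Lemma~\ref{lem:moves}(1), at most one pair of opposite corners is occupied at each constraint vertex. After pushes, we may assume that at most one corner is occupied there and that it contains $e_1$. By \eqref{eq:corners}, two of the three sums in the constraint equal $w_1+w_2+w_3+w_4$, and the third is no larger. So the variables form a solution $w$ of $\Sigma$, and they determine the $w_i$ as above.

If $r=0$, then all variables vanish and the track is empty. Hence $r>0$, and the special triangle gives $r\le2p$. By Lemma~\ref{lem:positive}, every edge of $\Gamma$ other than $\epsilon$ is occupied. If $r<2p$, then $\epsilon$ is occupied too. In that case the component of $M\setminus F$ containing $Z$ is a copy of the interior of the handlebody $Z$, and $F$ is compressible. Thus $w$ is normalised and $F$ is isotopic to $F_w$.
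\end{proof}

\section{Intersection numbers and the main theorem}\label{sec:lengths}

It remains to show that standard surfaces are essential, and that $\ell_{F_w}$ depends continuously and injectively on $w$. We first work in the closure $W$ of $M\setminus Z$, where this is straightforward, and then pass to $M$.

\subsection{Outside the hub}

Cut $W$ along the annuli in which the collars of the labelled loops meet the solid tori. The resulting \define{pieces} are these collars, the solid tori of the bigons and of the special triangle, and one copy of $Q$ for each constraint. The cutting annuli are $\pi_1$--injective, so the universal cover $\wt W$ is a tree of lifted pieces.

The surface $F_w$ meets a collar in parallel pants, and a solid torus in annuli that join distinct cutting annuli. It meets a copy of $Q$ in parallel copies of the four pants and of at most one four-holed sphere as in (Q1). Each of these sheets is $\pi_1$--injective in its piece, and distinct boundary lines of a lifted sheet lie on distinct lifted annuli. It follows that each component of the preimage of $F_w$ in $\wt W$ is a plane that meets each lifted annulus in at most one line. The same holds for $\del W=\del Z$, which is parallel to the surface of a track of the same kind.

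Let $T^W_w$ be the tree dual to these planes. For points $x,y\in\del\wt W$, let $d^W_w(x,y)$ be the distance between the corresponding vertices.

\begin{lemma}\label{lem:continuous}
For fixed $x$ and $y$, the function $d^W_w(x,y)$ extends to a continuous homogeneous function on the set of normalised solutions.
\end{lemma}

\begin{proof}
Choosing a corner $e_1e_j$ at each constraint vertex covers this set by finitely many rational convex cones. On each cone, the number of sheets of each type is linear in $w$. The tree dual to the sheets in a lifted piece is thus a fixed tree whose edge lengths are linear in $w$. Each lifted annulus determines a segment in it, and $T^W_w$ is obtained by gluing the trees along these segments. Finitely many lifted annuli separate $x$ from $y$. The distance is the minimum, over the choice of a point on each of their segments, of a sum of distances within pieces. This formula makes sense for real $w$ and is continuous and homogeneous. The formulas for two cones agree at the rational points of their intersection, and hence on all of it.
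\end{proof}

Let $U$ be the component of $M$ cut along $F_w$ that contains $Z$. Every edge of $\Gamma$ other than $\epsilon$ is occupied, so $B$ is parallel into $F_w$. Up to collars we can therefore write
\[
U=Z\cup_AU',\qquad U'\subset W.
\]
The annulus $A$ is parallel, through the solid torus of the special triangle, to the part of a cutting annulus that lies between the two middle sheets on the side labelled $r$.

\begin{proposition}\label{prop:essential}
Every standard surface is essential.
\end{proposition}

\begin{proof}
The universal cover $\wt U$ is a tree of copies of $\wt Z$ and $\wt{U'}$, glued along lifts of $A$. In each copy, the components of the preimage of $F_w$ are simply connected, and the two boundary lines of a lift of $A$ lie on different components. For $\wt Z$ this is Proposition~\ref{prop:hub}(3), and for $\wt{U'}$ it was shown above. So each component of $\del\wt U$ is a tree of simply connected surfaces, at most one in each copy. Thus $\del U$ is $\pi_1$--injective in $U$. The other complementary components lie in $W$, where $F_w$ is $\pi_1$--injective. Hence $F_w$ is $\pi_1$--injective in $M$. It has no sphere components, being a union of pants and annuli.
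\end{proof}

\subsection{Taut paths}

Let $T_w$ be the tree dual to the preimage of $F_w$ in $\wt M$. There is a natural map $T^W_w\to T_w$. We now show that every distance in $T_w$ can be computed in $T^W_w$ along a path that does not depend on $w$.

A \define{junction} is a lift to $\wt W$ of the solid torus of the special triangle. Its complement has three components: two \define{short branches} on the sides labelled $p$, and a \define{long branch} on the side labelled $r$. The junctions divide $\wt W$ in the pattern of a tree. A path in this tree makes a \define{sharp turn} at a junction if it passes from one short branch to the other. For $x,y$ outside the junctions, let $\kappa(x,y)$ be the number of sharp turns of the geodesic between them. If two geodesics are concatenated and pulled tight, then at most one new turn is created.

\begin{lemma}\label{lem:taut}
Let $x,y\in\del\wt W$ lie outside the junctions. Suppose that $\kappa(x,y)\le\kappa(x,\eta y)$ for all $\eta$ in the kernel of $\pi_1W\to\pi_1M$. Then for every standard surface $F_w$, the segment from $x$ to $y$ in $T^W_w$ embeds in $T_w$.
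\end{lemma}

\begin{proof}
For a component $S$ of $\del\wt W$, let $L_S$ be the tree whose vertices are the components of the preimage of $B$ in $S$ and whose edges are the lifts of $A$. The stabiliser of $S$ is a copy of $\pi_1\del Z$. Let $K_S$ be the kernel of its map to $\pi_1Z$. By Proposition~\ref{prop:hub}(3), $K_S$ acts freely on $L_S$, and the quotient has no loops or multiple edges. So each non-trivial element of $K_S$ moves every point of $L_S$ a distance at least $3$.

Suppose the segment does not embed. Then two consecutive planes $P\ne P'$ along it have the same image in $\wt M$. They bound a common complementary region $D$, with $x$ beyond $P$ and $y$ beyond $P'$. By Proposition~\ref{prop:essential}, $D$ lies over $U$, since the other regions embed in $\wt M$. The region $D$ is a tree of \emph{parts}, which are copies of $\wt{U'}$ and collars of components $S$ of $\del\wt W$. The map $D\to\wt U$ is injective on parts of the first kind, and is the quotient by $K_S$ on a collar. Define the \emph{gate} of $P$ at $S$ to be the vertex of $L_S$ along which $P$ runs, if there is one. Otherwise it is the edge of $L_S$ that separates $P$ from $S$ in $D$.

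\emph{Claim: For some $S$, a non-trivial $\eta\in K_S$ takes the gate of $P'$ to a cell that is equal or incident to the gate of $P$.}

If $P$ and $P'$ meet a common part, then they are identified in its image, and the claim follows. Otherwise take the shortest chain of parts from $P$ to $P'$. If its image in $\wt U$ backtracks, then two lifts of $A$ in one part are identified, and these are the gates. If it does not, then the common image of $P$ and $P'$ meets the image of every lift of $A$ along the chain. The first of these lifts does not meet $P$, so it becomes incident to $P$ in the image of the first part. This proves the claim.

Each edge of $L_S$ lies on a junction. If the gate of $P$ is an edge, then $x$ lies in the long branch of this edge; call the edge $f_x$. If the gate is a vertex, then $P$ crosses only those junctions along $S$ whose edges are incident to that vertex. Let $f_x$ be the incident edge whose long branch contains $x$, if there is one, and the vertex itself otherwise. In all cases, for every edge of $L_S$ other than $f_x$, the point $x$ lies in the short branch on the side of $f_x$. Define $f_y$ in the same way. By the claim, there is a vertex $b$ of $L_S$ such that each of $f_x$ and $\eta f_y$ is either $b$ or an edge at $b$.

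Let $k\in\{0,1,2\}$ be the number of edges among $f_x$ and $f_y$. Since $\eta$ moves $b$ a distance at least $3$, there are at least $3-k$ edges strictly between $f_x$ and $f_y$. The geodesic from $x$ to $y$ makes a sharp turn at each of them. Delete its portion from just before the first to just after the last of the junctions belonging to these edges, to $f_x$ and to $f_y$. Apply $\eta$ to the remaining final portion. Then join the two portions by a geodesic that runs along the component $b$, entering or leaving it through the junction of $f_x$ or $\eta f_y$ when that is an edge.

The inserted geodesic avoids the lifts of $A$, so it makes no sharp turns. Unless $f_x=\eta f_y$ is an edge, the new path can backtrack only at an end of the insertion where $f_x$ or $f_y$ is a vertex. Hence
\[
\kappa(x,\eta y)\le\kappa(x,y)-(3-k)+(2-k)<\kappa(x,y).
\]
If $f_x=\eta f_y$ is an edge, then at least two edges lie strictly between $f_x$ and $f_y$. The two portions can be joined directly in the long branch, creating at most one turn. Again $\kappa(x,\eta y)<\kappa(x,y)$, contrary to the hypothesis.
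\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:system}]
By Propositions~\ref{prop:standard} and~\ref{prop:essential}, the essential surfaces in $M$ are exactly the standard surfaces, up to isotopy. Their projective solutions are the rational points of $\PP(\Sigma)$, which are dense.

Fix a point $x\in\del\wt W$ outside the junctions. Let $o\in T_w$ be the vertex containing its image, and hence a lift of $Z$. Since $Z$ is a handlebody, $\pi_1W\to\pi_1M$ is onto. Given $g\in\pi_1M$, choose a preimage $h$ that minimises $\kappa(x,hx)$. By Lemma~\ref{lem:taut}, $d(o,go)=d^W_w(x,hx)$ for all standard $F_w$. We also have
\[
\ell_{F_w}(g)=\max\{0,\;d(o,g^2o)-d(o,go)\}.
\]
By Lemma~\ref{lem:continuous}, $\ell_{F_w}(g)$ therefore extends to a continuous homogeneous function $\ell_w(g)$ of the normalised solution $w$.

Next we recover $w$ from $\ell_w$. Let $z$ be a variable. Take points at the two ends of a lifted collar labelled $z$, the first on the same component of $\del\wt W$ as $x$. They have $\kappa=0$, so Lemma~\ref{lem:taut} applies. This gives an element $g_z\in\pi_1M$, independent of $w$, such that $d(o,g_zo)=w(z)>0$. Let $a$ be the element in Proposition~\ref{prop:hub}(3), acting on the lift of $Z$ at $o$. It preserves no lift of $A$ in this copy of $\wt Z$, so it preserves no other copy in the tree $\wt U$. Any boundary plane of $\wt U$ that it preserves must therefore meet this copy, and that is impossible too. Hence $o$ is the only point of $T_w$ fixed by $a$. The product of two elliptic isometries with disjoint fixed sets translates by twice the distance between these sets, so
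\[
\ell_w(a\,g_zag_z^{-1})=2\,w(z).
\]
By continuity, this holds for all normalised solutions.

Thus $[w]\mapsto[\ell_w]$ is a continuous injection of the compact space $\PP(\Sigma)$ into a Hausdorff space. It is a homeomorphism onto its image. The image is the closure of the set of classes of essential surfaces, which is $\PL(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a barycentric subdivision, we may assume that $K$ is a flag complex, with vertices $1,\ldots,n$. Take variables $p$, $r$, $x_1,\ldots,x_n$ and $y_2,\ldots,y_n$, and write $y_1=x_1$ and $s=y_n$. Let $\Sigma$ consist of
\[
x_i+p\ge p+p,\qquad y_j+p=y_{j-1}+x_j,\qquad r+p=s+s,
\]
together with the constraint $[\,x_i+p,\;x_j+p,\;x_i+x_j\,]$ for each pair $i\neq j$ not joined by an edge of $K$.

Put $a_i=x_i-p$. The displayed conditions say that $a_i\ge0$, that $y_j=p+a_1+\dots+a_j$, and that $r=p+2\sum a_i$. So (S1)--(S3) hold. The remaining constraints say that $a_ia_j=0$ for each non-edge. A solution is normalised exactly if $p=2\sum a_i>0$. Hence $\PP(\Sigma)$ is the set of non-negative vectors $(a_i)$ with sum one whose support is a simplex of $K$. This is $K$, and Theorem~\ref{thm:system} completes the proof.
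\end{proof}

\section{An application}\label{sec:application}

The equations in a system are homogeneous, but they can force the weights of every solution to be far apart. This gives the lower bound on genus.

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Take variables $p$, $r$ and $x_0,\ldots,x_n$, write $s=x_n$, and let $\Sigma$ consist of
\[
x_0+p\ge p+p,\qquad x_j+p=x_{j-1}+x_{j-1}\quad(1\le j\le n),\qquad r+p=s+s.
\]
Then $x_j-p=2^j(x_0-p)\ge0$, so (S1)--(S3) hold. There are $O(n)$ constraints, and $M_\Sigma$ has a triangulation with $O(n^2)$ tetrahedra. The normalised solutions form the single ray on which $p=2^{n+1}(x_0-p)$.

By Proposition~\ref{prop:essential}, $M_\Sigma$ contains an essential surface, and hence a connected one. Let $F$ and $F'$ be two connected essential surfaces. By Proposition~\ref{prop:standard}, they are represented by proportional standard tracks. A common multiple of these tracks represents both a union of parallel copies of $F$ and a union of parallel copies of $F'$. Hence $F$ and $F'$ are isotopic.

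In the track of $F$, the number $x_0-p$ is a positive integer, so $p\ge2^{n+1}$. Each point of a track contributes a pair of pants to its surface. Thus $-\chi(F)\ge2^{n+1}$, and the genus of $F$ is greater than $2^{n-1}$.
\end{proof}

In terms of the number $t$ of tetrahedra, the largest possible least genus therefore lies between $2^{\Omega(\sqrt t)}$ and $2^{O(t)}$. The square root comes from the size of the hub, and we have not been able to remove it.

\begin{question}
Is there a $c>0$ such that, for arbitrarily large $t$, some closed Haken manifold with $t$ tetrahedra contains no essential surface of genus less than $2^{ct}$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ago03} I.~Agol, \emph{Small 3--manifolds of large genus}, Geom. Dedicata \textbf{102} (2003), 53--64.

\bibitem{BH96} S.~Bleiler and C.~Hodgson, \emph{Spherical space forms and Dehn filling}, Topology \textbf{35} (1996), 809--833.

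\bibitem{BD17} J.~Brock and N.~Dunfield, \emph{Norms on the cohomology of hyperbolic 3--manifolds}, Invent. Math. \textbf{210} (2017), 531--558.

\bibitem{Bun74} P.~Buneman, \emph{A note on the metric properties of trees}, J. Combin. Theory Ser. B \textbf{17} (1974), 48--50.

\bibitem{CTW} D.~Cooper, S.~Tillmann and W.~Worden, \emph{The Thurston norm via spun-normal immersions}, arXiv:2109.04498.

\bibitem{CT08} F.~Costantino and D.~Thurston, \emph{3--manifolds efficiently bound 4--manifolds}, J. Topol. \textbf{1} (2008), 703--745.

\bibitem{DGR22} N.~Dunfield, S.~Garoufalidis and J.~H.~Rubinstein, \emph{Counting essential surfaces in 3--manifolds}, Invent. Math. \textbf{228} (2022), 717--775.

\bibitem{Ell26} B.~Ellefsen, \emph{Growth rate of essential surfaces via measured laminations}, arXiv:2608.08833.

\bibitem{FH88} W.~Floyd and A.~Hatcher, \emph{The space of incompressible surfaces in a 2--bridge link complement}, Trans. Amer. Math. Soc. \textbf{305} (1988), 575--599.

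\bibitem{FO84} W.~Floyd and U.~Oertel, \emph{Incompressible surfaces via branched surfaces}, Topology \textbf{23} (1984), 117--125.

\bibitem{FF98} B.~Freedman and M.~Freedman, \emph{Kneser--Haken finiteness for bounded 3--manifolds, locally free groups, and cyclic covers}, Topology \textbf{37} (1998), 133--147.

\bibitem{GHHR16} S.~Garoufalidis, C.~Hodgson, N.~Hoffman and J.~H.~Rubinstein, \emph{The 3D-index and normal surfaces}, Illinois J. Math. \textbf{60} (2016), 289--352.

\bibitem{HLP99} J.~Hass, J.~Lagarias and N.~Pippenger, \emph{The computational complexity of knot and link problems}, J. ACM \textbf{46} (1999), 185--211.

\bibitem{HST03} J.~Hass, J.~Snoeyink and W.~Thurston, \emph{The size of spanning disks for polygonal curves}, Discrete Comput. Geom. \textbf{29} (2003), 1--17.

\bibitem{Hat82} A.~Hatcher, \emph{On the boundary curves of incompressible surfaces}, Pacific J. Math. \textbf{99} (1982), 373--377.

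\bibitem{Hat99} A.~Hatcher, \emph{Measured lamination spaces for 3--manifolds}, manuscript, 1999.

\bibitem{JO84} W.~Jaco and U.~Oertel, \emph{An algorithm to decide if a 3--manifold is a Haken manifold}, Topology \textbf{23} (1984), 195--209.

\bibitem{LT26} M.~Lackenby and A.~Tsvietkova, \emph{Polynomially many surfaces of fixed Euler characteristic in a hyperbolic 3--manifold}, arXiv:2603.03716.

\bibitem{MS88} J.~Morgan and P.~Shalen, \emph{Degenerations of hyperbolic structures, II: Measured laminations in 3--manifolds}, Ann. of Math. \textbf{127} (1988), 403--456.

\bibitem{Neu92} W.~Neumann, \emph{Combinatorics of triangulations and the Chern--Simons invariant for hyperbolic 3--manifolds}, Topology '90, de Gruyter, 1992, 243--271.

\bibitem{NZ85} W.~Neumann and D.~Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology \textbf{24} (1985), 307--332.

\bibitem{Oer88} U.~Oertel, \emph{Measured laminations in 3--manifolds}, Trans. Amer. Math. Soc. \textbf{305} (1988), 531--573.

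\bibitem{Rab58} M.~Rabin, \emph{Recursive unsolvability of group theoretic problems}, Ann. of Math. \textbf{67} (1958), 172--194.

\bibitem{Til08} S.~Tillmann, \emph{Normal surfaces in topologically finite 3--manifolds}, Enseign. Math. \textbf{54} (2008), 329--380.

\bibitem{Wal11} G.~Walsh, \emph{Incompressible surfaces and spunnormal form}, Geom. Dedicata \textbf{151} (2011), 221--231.

\bibitem{Wor19} W.~Worden, \emph{Small knots of large Heegaard genus}, arXiv:1907.06820.

\end{thebibliography}

\end{document}
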